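\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Zb}{\breve{\mathbb Z}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\tn}{\tilde n}
\newcommand{\Mloc}{{\rm M}^{\rm loc}}
\newcommand{\An}{\mathcal A^{\rm naive}}
\newcommand{\Sh}{{\rm Sh}}
\newcommand{\Tr}{{\rm Tr}}

\begin{document}

\title[Semi-stable models over all ramified primes]{Semi-stable models for unitary Shimura varieties of self-dual level over all ramified primes}
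\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime that ramifies in an imaginary quadratic field. We show that every associated unitary Shimura variety whose level at $p$ is the stabilizer of a self-dual lattice has a semi-stable model after a finite base extension. The signature, the hermitian space and the lattice are arbitrary, and $p=2$ is allowed. No extension is needed unless $p=2$ and the lattice is odd of even rank. In the hardest case the level has positive depth, and we resolve a wildly ramified double cover.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
We study unitary Shimura varieties at a prime $p$ that ramifies in the underlying imaginary quadratic field, with level the stabilizer of a self-dual lattice. For odd $p$, semi-stable models were found by Pappas \cite{P} and Kr\"amer \cite{Kr} in signature $(n-1,1)$. Zachos \cite{Z} obtained them in signature $(n-2,2)$ by blowing up a splitting model. The splitting model in general signature is studied in \cite{BH}, and other vertex lattices in \cite{ZZ,HLS}. Yang, Zachos and Zhao \cite{YZZ} construct potentially semi-stable models for many PEL data with maximal parahoric level at odd $p$; ramified unitary groups are excluded there and announced for a sequel. For $p=2$, Yang \cite{Y1,Y2} studies local and integral models for odd unitary groups at special parahoric level.

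Here we treat every signature, every ramified prime and every self-dual lattice. The main difficulty is at $p=2$. There the stabilizer can be a congruence subgroup of positive depth, and the isometry class of the Dieudonn\'e lattice can jump on the special fiber. Resolving the local model of the lattice is then not enough to resolve the Shimura variety.

\subsection{}
Let $F_0$ be an imaginary quadratic field and $(W,\phi)$ a hermitian space over $F_0$ of signature $(r,s)$, with $1\le s\le r$ and $n=r+s$. Let $G=GU(W)$. For a prime $p$ ramified in $F_0$ put $F=F_0\otimes\Q_p$ and $V=W\otimes\Q_p$. Let $\pi$ be a uniformizer of $F$, let $\delta=\pi-\bar\pi$, and let $d$ be the valuation of $\delta$. Thus $d=1$ for odd $p$, and $d\in\{2,3\}$ for $p=2$.

Fix a self-dual lattice $\Lambda\subset V$ with stabilizer $K\subset G(\Q_p)$, and a sufficiently small level away from $p$. Write $\Sh_K$ for the Shimura variety over $F$. It is open and closed in the generic fiber of the moduli scheme $\An$ over $O_F$ of \cite[Definition 6.9]{RZ}. A scheme over a discrete valuation ring is \emph{semi-stable} if it is flat and regular and its special fiber is a reduced divisor with simple normal crossings. A \emph{semi-stable model} of $\Sh_K$ over an extension $O'$ of $O_F$ is a semi-stable $O'$-scheme with a proper morphism to $\An\otimes O'$ that identifies its generic fiber with the base change of $\Sh_K$.

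For $p=2$, an integral lattice is \emph{even} if $\phi(x,x)$ is always even, and \emph{odd} otherwise. We distinguish four cases:
\begin{itemize}
\item[(A)] $p$ is odd, or $\Lambda$ is even;
\item[(B)] $p=2$ and $n$ is odd;
\item[(C)] $p=2$, $n$ is even, $\Lambda$ is odd and $d=2$;
\item[(D)] $p=2$, $n$ is even, $\Lambda$ is odd and $d=3$.
\end{itemize}
For example, the standard lattices $\Z[i]^{r,s}$ and $\Z[\sqrt{-2}]^{r,s}$ of even rank belong to (C) and (D) respectively.

\subsection{}
Let $\breve F$ be the completed maximal unramified extension of $F$.

\begin{Theorem}\label{main}
a) In all cases, $\Sh_K$ has a semi-stable model over the ring of integers of a finite extension of $\breve F$.

b) In cases {\rm (A)} and {\rm (B)}, it has a semi-stable model over $O_F$.
\end{Theorem}

The existence theorem of \cite{Z} is the case of (b) with $p$ odd, $s=2$ and $V$ split. We do not determine the smallest possible extension in (a).

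For (b), we resolve the local model by $d$ rounds of blow-ups of a Grassmannian. Each round is an instance of complete quadrics or complete skew forms \cite{Th}. The use of these spaces for local models goes back to Faltings \cite{Fa}, and for odd $p$ nothing more is needed. Case (C) is a tame cover of a parahoric case.

In case (D), $\Lambda$ has a unique even neighbor $M$ containing its even sublattice. We pass from the level of $M$ to that of $\Lambda$ in two steps. The first chooses a $\pi$-torsion point, and we find a local model $\cH$ for it. The second is a wild double cover. We compare it with an Artin--Schreier cover $z^2+z=f/\pi$, for an explicit function $f$ on $\cH$, and make the latter clean in the sense of Kato \cite{Ka}. The idea of comparing ramification in the two characteristics through Breuil--Kisin modules appears in Hattori \cite{Ha}. The equation $z^2+z=\sigma^3$ that emerges at the critical point of $f$ is of the kind found by Imai and Tsushima \cite{IT} in Lubin--Tate spaces.

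In \S\ref{prelim} we define the local models, and in \S\ref{blow} we collect the blow-ups that we use. The local models are resolved in \S\ref{resol}, and $\cH$ is studied in \S\ref{marked}. Theorem \ref{main} is proved in \S\ref{shimura}.

\section{Preliminaries: lattices and local models}\label{prelim}

\subsection{Conventions}
Put $k=\overline{\mathbb F}_p$, $\Zb_p=W(k)$ and $O=O_{\breve F}$. We write $O'$ for the ring of integers of a finite extension of $\breve F$, which we enlarge as needed, and $\varpi$ for its uniformizer. An \emph{integral point} is a point with values in such a ring.

The \emph{size} of a fractional ideal, or of a vector, at an integral point is the largest absolute value of its generators, or coordinates. On a normal flat scheme, a fractional ideal that is trivial on the generic fiber is determined up to integral closure by its size. Hence the size determines the normalized blow-up. When we work at a closed point, inequalities refer to the integral points specializing to it.

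A scheme is \emph{toroidal} if it is log smooth over $O'$ for the log structure given by its special fiber. A \emph{monomial} is a local function that is invertible on the generic fiber. \emph{Transversal coordinates} at a closed point are functions vanishing there whose differentials are independent in the fiber of $\Omega^1(\log)$.

A toroidal scheme becomes semi-stable after a finite base extension, normalization and a log blow-up \cite{KKMS,Sa}. Log blow-ups also allow us to make finitely many monomials totally ordered by divisibility at each point. We call any combination of these operations a \emph{refinement}. Refinements are log \'etale up to base change.

A \emph{flow} on a complete local ring $R$ of a toroidal scheme is an $O'[[\varepsilon]]$-automorphism of $R[[\varepsilon]]$ that is the identity modulo $\varepsilon$. Its derivative $D$ is a log derivation. A flow lifts to refinements, and to the normalized blow-up of any ideal whose size it preserves.

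\subsection{Lattices}\label{lattices}
Every unit of $\Zb_p$ is a norm from $O$. The splitting arguments of \cite{J} therefore show that a self-dual $O$-lattice is a sum of hyperbolic planes if $p=2$ and it is even, and has an orthonormal basis otherwise. For $p=2$ we have $\Tr(\pi^jO)=2^{\lfloor (j+d)/2\rfloor}\Zb_2$.

If $\Lambda$ is odd, its vectors of even norm form a sublattice $L$ of colength one. Suppose also that $n$ is even. Over $O$, $\Lambda$ is then the orthogonal sum of an even lattice and a plane with Gram matrix $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$. It follows that $\phi(x,x)\bmod 2$ is a quadratic form on the plane $L^\#/L$. This form is non-degenerate in case (C), and the square of a nonzero linear form in case (D). The lattices strictly between $L$ and $L^\#$ are self-dual. In case (C), exactly two of them, $M$ and $M'$, are even, and they are defined over $W(\mathbb F_4)$. In case (D), exactly one, $M$, is even, and it is defined over $\Z_2$.

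Let $\mathcal L$ be the set of multiples of the following $O$-lattices:
\[
\text{(A)}\ \ \Lambda;\qquad \text{(B)}\ \ L,\ \Lambda,\ L^\#;\qquad \text{(C)}\ \ L,\ M,\ M',\ L^\#.
\]
It is closed under duals. There is a basis $e_1,\dots,e_n$ that splits all its members and for which there is a smallest member $\Lambda_i$ containing $e_i$:
\begin{itemize}
\item In (A), take any basis of $\Lambda$.
\item In (B), take $e_1$ of norm $1$ with even complement, and a basis of that complement. Then $\Lambda_1=\pi L^\#$, and $\Lambda_i=L$ for $i>1$.
\item In (C), take a hyperbolic basis of $M$ with $M'=\langle\pi e_1,\pi^{-1}e_2,e_3,\dots\rangle$. Then $\Lambda_1=M$, $\Lambda_2=\pi M'$, and $\Lambda_i=L$ for $i>2$.
\end{itemize}
We have $\phi(x,x)\in\Tr\,\phi(\Lambda_i,\Lambda_i)$ for all $x\in\Lambda_i$, except for $i=1$ in case (B), where $\Lambda_1$ is integral.

\subsection{Local models}
In cases (A)--(C), choose a lattice $T$ in a power of $V$ such that $\breve T=T\otimes\Zb_p$ is a direct sum of members of $\mathcal L$, each homothety class occurring at least $n$ times. In (C) we regard $M$ and $M'$ as lattices in $V\otimes W(\mathbb F_4)\cong V^2$. Let $B$ be the ring of matrices over $F$ that preserve $T$. Let $\mathcal Q$ be the module of quadratic forms $\sum c_{ij}\phi(x_i,x_j)$, with $(c_{ij})$ hermitian, that are integral on $T$.

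A \emph{structured module} over a ring $R$ is a finite projective $R$-module $H$ with a $B$-action and a linear map $q\mapsto q_H$ from $\mathcal Q$ to quadratic forms on $H$, such that $(q\circ a)_H=q_H\circ a$ for $a\in B$. A \emph{frame} is a $B$-linear isomorphism $T\otimes R\to H$ that respects the forms up to a common unit. Let $\cG$ be the group scheme of frames of $T$. Its generic fiber is $G$.

\begin{Lemma}\label{rigid}
Frames of structured modules lift along square-zero extensions $R\to R/I$ of local $\Zb_p$-algebras. In particular, $\cG$ is smooth.
\end{Lemma}

\begin{proof}
View $T_0=\bigoplus\Lambda_i$ as a direct summand of $\breve T$, and let $\mathbf e=(e_1,\dots,e_n)\in T_0$. Evaluation at $\mathbf e$ identifies the matrices that map $T_0$ into $\breve T$ with $\breve T$. So $\breve T$ is projective over $B\otimes\Zb_p$ and generated by $\mathbf e$, and the frame lifts as a module isomorphism. The forms are then determined by the functional $q\mapsto q_H(\mathbf e)$ on the module $\mathcal Q_0$ of integral forms on $T_0$.

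We may move $\mathbf e$ by $y\in T_0\otimes I$ and the common unit by $c\in I$. This changes the functional by $\partial q(\mathbf e,y)+cq(\mathbf e)$, where $\partial q$ is the polar form. So it suffices to show that $T_0\oplus\Zb_p\to\mathcal Q_0^\vee$ is onto. Dually, a rational form $q$ for which $q(\mathbf e)$ and $\partial q(\mathbf e,T_0)$ are integral must lie in $\mathcal Q_0$.

The second condition says that $\sum_j\bar c_{ij}e_j\in\delta^{-1}\Lambda_i^\#$. This lattice belongs to $\mathcal L$, so it contains $\bar c_{ij}\Lambda_j$. Hence $\Tr(c_{ij}\phi(\Lambda_i,\Lambda_j))$ is integral for all $i,j$. Thus every term of $q$ is integral, except possibly $c_{11}\phi(x_1,x_1)$ in case (B). That term is integral because $q(\mathbf e)$ is.
\end{proof}

Let $\Mloc$ be the closure of the flag variety $Gr(s,n)_F$ of the Shimura datum in the Grassmannian of $T\otimes O_F$. It carries an action of $\cG$. Over $O$ it has a universal subbundle $\cF_{\Lambda'}$ for each $\Lambda'\in\mathcal L$.

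Choose a basis of a self-dual member. Let $b$ be the bilinear form on $E=O^n$ given by its Gram matrix, and let $t=\pi\otimes1$. The tensor product of that member with $O$ over $\Zb_p$ is $E\oplus tE$, and an $s$-plane $\cW$ in the generic fiber corresponds to
\begin{equation}\label{F}
\cF=\{x+(t-\pi)y\ :\ x\in\cW,\ b(\cW,x-\delta y)=0\}.
\end{equation}
Let $N$ be the matrix of $b$ on $\cW$. On a flat scheme over $Gr(s,E)$, formula \eqref{F} shows that $\cF$ extends to a subbundle as soon as the graph of $N/\delta$ does.

An element $k_0+tk_1$ of $\cG$ acts on $\cW$ by $k_+=k_0+\pi k_1$. It satisfies
\begin{equation}\label{act}
b(k_+x,(k_+-\delta k_1)y)=c\,b(x,y)
\end{equation}
for a unit $c$. So it preserves $b$ modulo $\delta$ up to a unit.

For $p=2$, let $\cN\subset E\otimes\cO$ be the preimage of the image of $\cF$ in $(E\oplus tE)/t=E/2E$. In case (C) we apply this to $M$, and we choose a $\Zb_2$-rational linear form $\ell$ whose kernel modulo $\pi$ is $L$.

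\begin{Lemma}\label{extend}
Let $X$ be a normal flat $O$-model of $Gr(s,n)$. In cases {\rm (A)} and {\rm (B)}, suppose that $\cF_\Lambda$ extends to a subbundle on $X$. In case {\rm (C)}, suppose that $\cF_M$ does and that the ideal $\ell(\cN)$ is invertible. Then $X$ maps to $\Mloc$.
\end{Lemma}

\begin{proof}
In case (C), $L\otimes\cO_X$ is the kernel of $(v_0+tv_1,c)\mapsto\ell(v_0)-2c$ on $(M\otimes\cO_X)\oplus\cO_X$. So $\cF_L$ extends as the kernel of the surjection $\cF_M\oplus\cO_X\to\ell(\cN)$.

At a $k$-point of $\Mloc$, take the preimage of each $\cF_{\Lambda'}$ in $\Lambda'$. For the form $\phi/p$, these lattices have the same colengths and duality relations as the $\Lambda'$, and they are even when $\Lambda'$ is. By \S\ref{lattices} they are determined, up to finitely many choices, by the one attached to $\Lambda$, or by the two attached to $M$ and $L$. So $\Mloc$ is finite and birational over the corresponding closure in fewer Grassmannians. We conclude by the normality of $X$.
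\end{proof}

\section{Some blow-ups}\label{blow}

Throughout this section, $X$ is semi-stable and \emph{marked}: its special fiber is written as an ordered sum of smooth divisors, which may be empty or disconnected.

\subsection{Complete forms}
Let $\Delta$ be a sum of distinct marked divisors. A coherent sheaf $\cC$ is \emph{generic} if, near each closed point, it is the cokernel on $\Delta$ of a symmetric or alternating matrix $\Phi$ that vanishes at the point and whose independent entries are transversal coordinates.

\begin{Lemma}\label{complete}
If $\cC$ is generic, there is a sequence of blow-ups in smooth centers of the special fiber whose result is marked semi-stable and on which all Fitting ideals of $\cC$ are invertible. At an integral point, the sizes of the centers and of the new marked divisors depend only on the sizes of the old marked divisors and on the isomorphism class of the pull-back of $\cC$.
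\end{Lemma}

\begin{proof}
Let $\Delta_1=V(z)$ be the first marked divisor in $\Delta$, and let $c$ bound the fiber dimension of $\cC$ on it. Blow up $(z)+{\rm Fitt}_{c-1}\cC$. Near a point of the center, this ideal is generated by $z$ and the entries of a $c\times c$ matrix $\Phi$. So the blow-up is semi-stable. If $z'$ defines the exceptional divisor, then $z=z'z''$ and $\Phi=z'\Phi'$. Put this divisor last in the marking, replace $\Delta$ by its strict transform, and replace $\cC$ by $z'\cC$. The new sheaf is the cokernel of $\Phi'$ on the new $\Delta$.

It is again generic. Indeed, at a point $y$ it is presented by the Schur complement of a maximal invertible principal block of $\Phi'(y)$. This Schur complement is a submersive function of $\Phi'$, homogeneous of degree one, and zero at $y$. In the chart $z''=1$, the entries of $\Phi'$ are free coordinates. In the other charts, one entry is $1$ and the rest are free, and by homogeneity the Schur complement is still submersive.

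The Fitting ideals have changed by powers of $z'$. On the strict transform of $\Delta_1$, the fiber dimension is now less than $c$. Continue down to $c=1$, delete $\Delta_1$ from $\Delta$, and repeat. The last assertion follows from this description.
\end{proof}

Let $\cK$ be a free module. Let $\cU\subset(\cK\oplus\cK^\vee)\otimes\cO_X$ be a Lagrangian subbundle for the hyperbolic quadratic form, resp.\ the symplectic form. Let $\cC$ be the cokernel of $\cU\to\cK^\vee$ on the special fiber.

\begin{Lemma}\label{round}
a) If $\cC$ is generic, then after the blow-ups of Lemma \ref{complete} the image of $\cU$ under $(1,\varpi^{-1})$ extends to a Lagrangian subbundle.

b) Suppose that a smooth group acts on the marked scheme $X$, and by isometries on $\cK\oplus\cK^\vee$, preserving $\cU$. View its Lie algebra as a space of alternating, resp.\ symmetric, forms. If at each closed point $y$ these restrict onto all such forms on $\cU_y\cap\cK_y$, then $\cC$ is generic.
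\end{Lemma}

\begin{proof}
Write $\cK=\cK_1\oplus\cK_2$, with $\cK_1$ lifting $\cU_y\cap\cK_y$. Near $y$, $\cU$ is the graph of an alternating, resp.\ symmetric, map $\cK_1\oplus\cK_2^\vee\to\cK_1^\vee\oplus\cK_2$. Its first diagonal block $\Phi$ vanishes at $y$ and presents $\cC$. Rescaling divides $\Phi$ by $\varpi$ and leaves the other blocks integral. The graph of $\Phi/\varpi$ extends once ${\rm Fitt}_0\cC$ is invertible. This gives (a).

For (b), the orbit of $y$ lies in its stratum, and the derivative of $\Phi$ along the orbit is the restriction map.
\end{proof}

\subsection{Diagonal ideals}
The local hypotheses in the next lemma may be checked after completion or after a smooth surjective base change.

\begin{Lemma}\label{diag}
Consider fractional ideals on $X$ that are trivial on the generic fiber.

a) Suppose that, locally, $\mathfrak c_1,\dots,\mathfrak c_m$ are generated by monomials and by monomial multiples of members of one system of transversal coordinates $t_i$. Then they become invertible on a toroidal modification. It is the normalized blow-up of the $\mathfrak c_j$ and of finitely many sums of two products of powers of the $\mathfrak c_j$ and the ideals of the marked divisors.

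b) Suppose that $\mathfrak k$ locally has the size of $(m_0,m_1t_1^2,\dots,m_jt_j^2)$, with totally ordered monomials $m_i$. Then it becomes invertible on a toroidal modification to which all flows preserving its size lift.
\end{Lemma}

\begin{proof}
a) If we add the divisors $t_i=0$ to the log structure, all these blow-ups are log blow-ups. Divide a generator of each $\mathfrak c_j$ by each monomial coefficient occurring in $\mathfrak c_j$. Choose the extra blow-ups so that these ratios, together with $1$, are totally ordered. Consider a point where $t_i$ has not become a monomial. The only condition that its chart imposes on $t_i$ is divisibility by some of these ratios, hence by a single monomial $m$. So $t_i/m$ is a free coordinate, and its divisor can be dropped from the log structure.

b) We may take $\mathfrak k$ integrally closed, and integral after multiplying by a power of $\varpi$. For each reduced divisor $\Delta$ in the special fiber, put $\mathfrak c_\Delta=\{h:h^2\in\mathfrak k(-\Delta)\}$. This ideal is defined by monomial valuations in the boundary equations and the $t_i$. Since the $m_i$ are totally ordered, it is generated by monomials and monomial multiples of the $t_i$. Moreover, $\mathfrak k$ has the size of $\sum_\Delta\mathfrak c_\Delta^2(\Delta)$, as one sees by taking for $\Delta$ the odd part of ${\rm div}(m_i)$. Now apply (a) and order the monomials.
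\end{proof}

\subsection{Double covers}
A function $c$ on the generic fiber is \emph{clean of size $|\nu|$} at a closed point if $\nu$ is a monomial with $|\nu|>1$, the function $c/\nu$ is regular, and $Dc/\nu$ is a unit for some log derivation $D$ over $O'$.

\begin{Lemma}\label{cover}
Suppose that a double cover of the generic fiber of $X$ is given at each closed point of the special fiber by $z^2+z=c$, where $1+4c$ is a unit and $c$ is regular or clean. Then the normalization of some blow-up of $X$ in this cover is toroidal.
\end{Lemma}

\begin{proof}
Another such equation has $c'=c(1+2h)^2+h+h^2$, with $1+2h$ a unit. If $c$ is clean, no such change lowers its pole order along a component. So $\nu$ is determined up to a unit. Let $z_0$ be the product of the boundary equations that occur in $\nu$ with odd exponent. Since $h^2/\nu$ is regular, $z_0$ divides $(h+h^2)/\nu$. So the ideals $(c/\nu,z_0)$ glue. Where $c/\nu$ vanishes, it is a transversal coordinate, so the blow-up of these ideals is toroidal.

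On the blow-up there are three possibilities. If $c$ is regular, the cover is \'etale. If $c=c_1/\eta^2$, with $\eta$ a non-unit monomial and $dc_1\ne0$, the cover is the toroidal hypersurface $\zeta^2+\eta\zeta=c_1$. Otherwise $c$ is a monomial with $d\log c\neq0$, and defines a log smooth map to $(\mathbb P^1,\infty)$. The cover is then the saturated pull-back of $z\mapsto z^2+z$. It is therefore log smooth over $(\mathbb P^1,\infty)$, and hence over $O'$.
\end{proof}

\section{A resolution for the local model}\label{resol}

\begin{Theorem}\label{Y}
In cases {\rm (A)} and {\rm (B)}, there is a $\cG$-equivariant sequence of blow-ups $Y$ of $Gr(s,E)$, defined over $O_F$, which is marked semi-stable and maps to $\Mloc$. In case {\rm (A)}, the elementary divisors of $N$ modulo $\delta$ are monomials on $Y$, each comparable with every power of $\pi$, and they determine the sizes of the centers.
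\end{Theorem}

\begin{proof}
For odd $p$, take an orthonormal basis. Then $N$ defines a smooth map from the scheme of bases of $\cW$ to the symmetric matrices. Apply Lemma \ref{round} to its graph, and conclude as in the last paragraph below.

Now let $p=2$. Choose $b$ symmetric, with $b(x,x)=\ell(x)^2+2q(x)$. Here $q$ is the hyperbolic form on the even part, $\ell$ is the $e_1$-coordinate in (B), and $\ell=0$ in (A). Let $\mathbb U$ be the affine space of quadratic forms on $O^s$, written as upper triangular matrices $Q$, together with a column $\ell$ in case (B). On $\mathbb U$ put
\[
N=\ell\ell^t+Q+Q^t,\qquad J=Q-Q^t.
\]
We first make the graph of $N/\delta$ extend over a blow-up of $\mathbb U$.

\emph{Round 1.} Let $\tilde J=J$ in (A), and $\tilde J=\left(\begin{smallmatrix}J&\ell\\-\ell^t&0\end{smallmatrix}\right)$ in (B). Apply Lemma \ref{round} to the graph of this generic alternating matrix. We obtain $Y_1$, on which the graph $\cU_1$ of $\tilde J/\pi$ extends. In (B) it is given by
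\[
\pi\xi=Jx+\ell x_0,\qquad \pi\xi_0=-\ell^tx .
\]

\emph{Round 2.} In (A), apply Lemma \ref{round} to $\cU_1$ with the same decomposition. In (B), use instead $(\xi,x_0)$ as the projection to $\cK^\vee$.

To check genericity, let the general linear group and the translations of $\tilde J$ by $\pi$ times an alternating matrix act on $\mathbb U$, fixing the diagonal of $Q$. They act on $Y_1$. Their Lie algebra consists of the alternating forms that vanish on the old $\cK^\vee$. That space meets the new $\cK$ in dimension at most one, so Lemma \ref{round}(b) applies. We obtain $Y_2$.

The graph of $N/2$ extends on $Y_2$. Since $N\equiv J+\ell\ell^t \pmod 2$, this is clear in (A). In (B), we have obtained the Lagrangian subbundle
\[
\pi^2\xi=Jx+\pi\ell x_0,\qquad \pi\xi_0=-\ell^tx.
\]
The vectors with $x=\xi=0$ and $(x_0,\xi_0)=(1,\pm1)$ are anisotropic. So the locus $x_0+\xi_0=0$ in this subbundle has constant rank $s$, and its projection to $(x,\xi)$ is injective on fibers. The image is the graph of $(J+\ell\ell^t)/\pi^2$.

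\emph{Invariance.} At an integral point, the sheaves of rounds 1 and 2 depend only on $N$ modulo $2$. This is clear in (A). In (B), $N'\equiv N$ forces
\[
\ell'=\ell+\pi m,\qquad J'=J+\pi(\ell m^t-m\ell^t)+\pi^2J''
\]
with $m$ and $J''$ integral. So $\tilde J'\equiv\tilde J\pmod\pi$. The substitution $x_0'=x_0-\pi m^tx$ identifies $\cU_1$ with $\cU_1'$, and gives $(\xi',x_0')\equiv(\xi+mx_0,x_0)\pmod\pi$. This proves the claim. The sheaves are also unchanged by a change of basis. Hence, after taking a square root, they are unchanged when $N$ is multiplied by a unit.

\emph{Round 3, if $d=3$.} A symmetric matrix $S$ acts on $\mathbb U$ by adding $S(x,x)$ to the quadratic form. By invariance, the action lifts to $Y_2$, and it adds $S$ to $N/2$. So the symplectic case of Lemma \ref{round} applies to the graph of $N/2$. Afterwards the graph of $N/2\pi$ extends. The sheaf of this round depends only on the elementary divisors of $N$ modulo $\delta$.

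\emph{Passage to the Grassmannian.} Send a basis of $\cW$ and a parameter $\tau$ to the restriction of $(\ell,\ q+\tau b(x,x))$ to $\cW$. This multiplies $N$ by $1+2\tau$. The map to $\mathbb U$ is smooth along the special fiber. Indeed, moving the basis varies $\ell$ freely, and it varies $Q$ by any form that vanishes on the kernel of the projection of $\cW$ to the even part. That kernel is at most a line, on which $\ell\neq0$, and $\tau$ supplies $\ell^2$.

The sizes of all centers depend only on the similarity class of $\phi$ modulo $\delta$ on $\cW$. So the blow-ups descend to $Gr(s,E)$, and they are stable under Frobenius and, by \eqref{act}, under $\cG$. The map to $\Mloc$ exists by Lemma \ref{extend}. The last assertion holds because all Fitting ideals of each round have become invertible.
\end{proof}

\begin{Proposition}\label{YC}
In case {\rm (C)}, $\Mloc$ has a $\cG$-equivariant projective toroidal modification over $O$.
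\end{Proposition}

\begin{proof}
Let $Y$ be the scheme of Theorem \ref{Y} for $M$. Since $\delta/2$ is a unit, we can take $b=(\delta/2)J$, with $J$ the standard symplectic form. Then $Sp(J)$ acts on $Y$. By \eqref{F}, $\cN$ is generated by $2E$ and the vectors $x-\pi y$.

Work at an integral point. For two elements of $\cF$ we have $J(x,x')=\delta J(x,y')=\delta J(y,x')$. Hence
\[
J(x-\pi y,x'-\pi y')=-(\pi+\bar\pi)J(x,y')+\pi^2J(y,y')\equiv0\pmod{\pi^2}.
\]
Also, $E/\cN$ is the cokernel of $t$ on $(E\oplus tE)/\cF$, so its Fitting ideal is $(\pi^n)$. Therefore $\pi^{-1}\cN$ is self-dual, and its elementary divisors are determined by those of $\cN+\pi E$. The latter module is spanned by $\pi E$ and $\{x\in\cW:Nx\equiv0\bmod\delta\}$. By Theorem \ref{Y}, the elementary divisors of $\cN$ are thus monomials on $Y$. Locally, $\cN=\bigoplus c_i\cO v_i$ for monomials $c_i$ and a basis $v_i$ of $E\otimes\cO$.

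Pull back along the action map $Sp(J)\times Y\to Y$. The ideal $\ell(\cN)$ becomes $(c_i\,\ell(gv_i))_i$. The $\ell(gv_i)$ are units or transversal coordinates, since $g\mapsto\ell\circ g$ is smooth. The ideal $\ell(\cN)$ is $\cG$-invariant, so Lemmas \ref{diag}(a) and \ref{extend} finish the proof.
\end{proof}

\section{A local model with a marked vector}\label{marked}

In this section $p=2$, $d=3$ and $\bar\pi=-\pi$. Let $Y$ and $\cG$ be attached to an even self-dual lattice $M$. Thus $b$ is the polar form of a split quadratic form $q$ on $E$.

\subsection{Coordinates}
Let $U\subset Y$ be the open set on which $\cF$ projects isomorphically to $tE$. There $\cF=(t-\pi g)E$ and $\cN=\pi gE$, where $g$ is $-1$ on $\cW$ and $1$ on $\cW^\perp$.

The $\cG$-translates of $U$ cover $Y$. Indeed, at a $k$-point let $E_1$ be the projection of $\cF$ to $E$. Then $\cF$ defines a map $E_1\to tE/tE_1^\perp=E_1^\vee$, and the point lies in $U$ if this map is invertible. The elements $1+tS$ of $\cG(k)$ add an arbitrary symmetric form to it.

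Locally on $U$, choose a basis $w_i$ of $\cW$ that gives a Jordan splitting. Thus $N/2$ is block diagonal, and the block containing $i$ is a monomial $n_i$ times an invertible matrix. We have $|\pi|\le|n_i|\le|2|^{-1}$. Put $\tn_i=n_i$ if $|n_i|\le1$, and $\tn_i=1$ otherwise. By Witt's theorem, since $n\ge2s$, there are vectors $w_i^*$ dual to the $w_i$ that span a totally singular subbundle. Write a vector as
\[
v=\sum\alpha_iw_i+\sum\beta_iw_i^*+x,
\]
with $x$ orthogonal to all $w_i$ and $w_i^*$, and put $\lambda=N\alpha+\beta=b(v,\cdot)|_\cW$. Then
\[
q(v)=\alpha\cdot\lambda-q(\alpha)+q(x).
\]
Set
\[
u=gv,\qquad y=v-u=2N^{-1}\lambda\in\cW,\qquad f=q(y)=b(y,v).
\]
We are interested in the pairs $(\cW,v)$ with
\begin{equation}\label{domain}
q(v)=1,\qquad |u|=|v|^2 .
\end{equation}
For these, $1\le|v|\le|\pi|^{-1}$ and $f=2-b(u,v)$. Define the sizes
\begin{align*}
\mathfrak a_\tau&=\max\big(|\alpha_i|\min(1,|\tn_i/\tau|),\ |\lambda|,\ |x|,\ |\pi u|\big),&&\tau\in\{1,\tn_1,\dots,\tn_s\},\\
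\mathfrak b_\tau&=\max\big(|\lambda_i|\min(1,|\tau/n_i|),\ |\pi u|\big),&&\tau\in\{n_1,\dots,n_s\},
\end{align*}
and the norm
\[
\|v\|=\max\big(|\tn_i|^{1/2}|\alpha_i|,\ \|\lambda\|,\ |x|\big),\qquad \|\lambda\|=\max|\tn_i|^{-1/2}|\lambda_i| .
\]
In $\mathfrak a_\tau$ and in $\|v\|$ we may replace $\lambda$ by $\beta$. Under \eqref{domain}, the term $|\pi u|$ in $\mathfrak a_\tau$ is redundant. Note that $|\pi|^{1/2}|w|\le\|w\|\le|\pi|^{-1/2}|w|$ for every vector $w$, and that $\|y\|\le\|\lambda\|\le\|v\|$.

\begin{Proposition}\label{H}
There is a toroidal $SO(E)$-scheme $\cH$ over $U$ whose integral points are the pairs \eqref{domain}. It is obtained by normalized blow-ups of ideals whose sizes are built from $|u|$, $|v|$, $\mathfrak a_\tau$, $\mathfrak b_\tau$ and the marked divisors, and these sizes are monomial on it.
\end{Proposition}

\begin{proof}
Start from $U\times\mathbb A^n$, with coordinates $\pi\alpha,\pi\lambda,\pi x$. On it, read $|v|$ as $\max(1,|v|)$ and $|u|$ as $\max(1,|v|,|\lambda_i/n_i|)$; this changes nothing under \eqref{domain}. Apply Lemma \ref{diag}(a) to the sizes in the statement, order the monomials that occur below, and keep the open part where $|u|=|v|^2$. Let $\cH$ be the closure of $q(v)=1$ in it.

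At a point of $\cH$, choose monomials $\alpha_i^*,\lambda_i^*,x^*$ of sizes $\mathfrak a_{\tn_i},\mathfrak b_{n_i},\mathfrak a_1$. Consider the following substitutions, each of which keeps the remaining coordinates among $\alpha,\lambda,x$ fixed:
\begin{equation}\label{flows}
\begin{array}{l|l|l}
\text{substitution}&Dq(v)&Df\\ \hline
w_i\mapsto w_i+\varepsilon\tn_iw_i^*&-\tn_i\alpha_i^2&-\tn_iy_i^2\\
\lambda_i\mapsto\lambda_i+\varepsilon\lambda_i^*&\alpha_i\lambda_i^*&2y_i\lambda_i^*\\
\alpha_i\mapsto\alpha_i+\varepsilon\alpha_i^*&\alpha_i^*\beta_i&0\\
x\mapsto x+\varepsilon x^*x',\ \ |x'|\le1&x^*b(x,x')&0
\end{array}
\end{equation}
They preserve the $|n_i|$ and all the sizes above, so they are flows on the ambient scheme.

Let $m=\max(|\alpha_i^*\lambda_i^*|,|\tn_i\alpha_i^{*2}|,|x^*|^2)$. Then $|q(v)|\le m$, and so $m\geq1$. Let $m'\le m$ be the largest size in the middle column of \eqref{flows}. It suffices to show that $m'=m$, for then $\cH$ is cut out by a transversal coordinate.

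Looking at which of $\alpha_j,\beta_j,x$ attains $\mathfrak a_\tau$, we find $|\tau|\mathfrak a_\tau^2\le m'$. It remains to bound $|\alpha_i^*\lambda_i^*|$. If $|\alpha_i^*|=|x^*|$, it is at most $|x^*|^2\le m'$. Otherwise $|\alpha_i^*|=|\alpha_j|\min(1,|n_j/n_i|)$ for some $j$, with $|n_i|,|n_j|<1$. Since $\min(1,|n_j/n_i|)|\lambda_i^*|\le|\lambda_j^*|$, we get $|\alpha_i^*\lambda_i^*|\le|\alpha_j\lambda_j^*|\le m'$.
\end{proof}

\subsection{Cleaning the function $f/\pi$}
Put $\gamma(\theta)=\theta^2/(\pi(1-\theta))$. Enlarge $O'$ so that it contains $\sqrt\pi$, a root $\theta_0$ of
\[
\theta_0^4=\pi(1-\theta_0),
\]
and, in its fraction field, a root $h_0$ of $h_0^2+h_0=\gamma(\theta_0)$. Define
\[
\omega=|\pi|^{1/2}|u|,\qquad \kappa=\max\Big(\omega,\min_{|\theta|\le1}\|y-\theta v\|\Big),\qquad \kappa_0=\max(\omega,\|y-\theta_0v\|).
\]

\begin{Proposition}\label{clean}
Starting from $\cH$, Lemma \ref{diag} can be applied successively to $\kappa^2$, $\kappa_0^2$ and $\max(|f|,\omega^2)$, each time after any sufficiently fine refinement. After a further refinement, at each closed point there is a function $h$ with $|h|^2\le|\pi|^{-1}$ such that either $|u|=1$ and $f/\pi-h^2-h$ is regular, or $f/\pi-h^2-h$ is clean of size at least $|u|^2$.
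\end{Proposition}

\begin{proof}
The squares of $\|v\|$, $\max(\|y\|,\omega)$ and $\max(\|\lambda\|,\omega)$ are maxima of monomials among
\[
\tn_i\alpha_i^{*2},\quad x^{*2},\quad \lambda_i^{*2}/\tn_i,\quad \tn_i\lambda_i^{*2}/n_i^2,\quad \omega^2 .
\]
So we may assume that they are monomial. If $|u|>1$, then $|y-\theta v|=|u|$ for $|\theta|\le1$, and hence $\|y-\theta v\|\ge\omega$. Therefore
\begin{equation}\label{kappa}
\kappa=\min_\theta\|y-\theta v\|\qquad\text{unless }\kappa^2=|\pi|,\text{ in which case }|u|=1 .
\end{equation}

Fix a closed point. If $\|y\|<\omega$, then $|u|=1$, the function $f/\pi$ is regular, and the three sizes are already monomial. So assume $\|y\|\ge\omega$. Call the point \emph{critical} if $\|y-\theta v\|<\|y\|$ for some $\theta$. This is a condition on the closed point.

\emph{Step 1: non-critical points.} Here $\kappa=\|y\|$ and $\kappa_0=\max(\kappa,|\theta_0|\|v\|)$ have monomial squares, and $|f|\le\kappa^2$. We claim that some flow on $\cH$ has $|Df|=\kappa^2$, so that $h=0$ works.

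Otherwise, on the flows \eqref{flows}, the reduction of $Df/\kappa^2$ is a nonzero multiple of that of $Dq(v)/m$. The first row then shows that the reductions of $(\tn_i\alpha_i^2/m)_i$ and $(\tn_iy_i^2/\kappa^2)_i$ are nonzero and proportional. Since $|2y_i\lambda_i^*|<\omega^2$, the other rows give $|Dq(v)|<m$. The second row, at an index attaining $\|y\|$, gives $\|y\|^2<m$. The last two rows give $|\beta|^2,|x|^2<m$. If $|n_i|<1$, then
\[
|\beta_i|\,|n_i|^{-1/2}\le\max(\|y\|,|2|m^{1/2})<m^{1/2}.
\]
So $\|v\|$ is attained only by $\alpha$, and the point is critical. This proves the claim.

\emph{Step 2: the blow-ups at a critical point.} Choose $j$ with $\|y\|=|\tn_j|^{1/2}|y_j|$. Then $\alpha_j$ attains $\|v\|$. Put
\[
\theta=y_j/\alpha_j,\qquad e=y-\theta v,\qquad e_i=y_i-\theta\alpha_i .
\]
The function $\theta$ is a monomial with $|\theta|\geq|\pi|^{1/2}$. The $\lambda$-coordinate of $e$ is $(2-\theta)\lambda$, and $\|e\|<\|y\|\le\|\lambda\|$, so $|\theta|<1$. We have
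\[
\kappa=\max\big(|\tn_i|^{1/2}|e_i|,\ |\theta x|,\ |\theta|\|\lambda\|,\ \omega\big),\qquad
\kappa_0=\max(\kappa,\ |\theta-\theta_0|\,\|v\|).
\]

Let $S_i$ be the first flow of \eqref{flows}, performed with $y$ fixed instead of $\lambda$. It fixes $\theta$, $x$, all $e_l$ and $\|\lambda\|$, and it has
\[
Dq(v)=\tn_i\alpha_i(y_i-\alpha_i),\qquad Df=\tn_iy_i^2 .
\]
For $i=j$ we have $|Dq(v)|=\|v\|^2=m$. So any ambient flow can be corrected by $S_j$ to a flow on $\cH$. The correction adds $\theta^2(1-\theta)^{-1}Dq(v)$ to $Df$. From now on all flows are corrected in this way.

For $i\ne j$, let $e_i^*$ be the larger of $\lambda_i^*/n_i$ and $\theta\alpha_i^*$. Moving $y_i$, $\alpha_i$ or $x$ shows that the $e_i/e_i^*$ and the coordinates of $x/x^*$ are regular, with independent differentials. So Lemma \ref{diag}(b) applies to $\kappa^2$.

The flow $\alpha\mapsto(1+\varepsilon)\alpha$ preserves $\kappa$ and has $D\theta=-\theta$. Once $\theta$ and $\theta_0$ are comparable, $\sigma=\theta-\theta_0$ is therefore a monomial, or $\theta_0$ times a transversal coordinate. So Lemma \ref{diag}(b) next applies to $\kappa_0^2$.

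\emph{Step 3: a useful flow.} Consider a point above the critical point at which $\kappa^2>|\pi|$. By \eqref{kappa}, $\kappa=\|e\|$. We find a flow that preserves $\kappa$ and $\kappa_0$ and satisfies
\begin{equation}\label{good}
|Df|=\kappa^2,\qquad |D\theta|\le\kappa/\|v\| .
\end{equation}
Compute $\|e\|$ in the coordinates $(\alpha,\beta,x)$. There are three possibilities.

If $\kappa=|\theta x|$, move $x$ by a vector $x'$ with $|x'|=|x|$ and $|b(x,x')|=|x|^2$.

If $\kappa=|\theta\beta_i||\tn_i|^{-1/2}$, move $\alpha_i$ by $\beta_i/\tn_i$, so that $Dq(v)=\beta_i^2/\tn_i$. We must check that $|\beta_i/\tn_i|\le|\alpha_i^*|$ near the critical point. This is clear if $|\tn_i|=1$. If $|n_i|<1$, then $\lambda_i$ also attains $\kappa\ge|\theta|\|y\|$. So the block of $i$ contains an index attaining $\|y\|$, and hence $\|v\|$. This gives $|\alpha_i^*|\ge\|v\||n_i|^{-1/2}\geq|\beta_i/n_i|$.

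In the remaining case, $\kappa=|\tn_i|^{1/2}|e_i|$ for some $i$, and no $\beta$-coordinate attains $\kappa$. Then $|\tn_i|^{1/2}|\theta y_i|<\kappa$. For $|n_i|>1$ this holds because $|y_i|<\|\lambda\|$. For $|n_i|\le1$, equality would make a $\lambda$-coordinate in that block, and hence a $\beta$-coordinate, attain $\kappa$. The corrected flow $S_i$ has
\[
Df=\tn_ie_i\big((2-\theta)y_i-e_i\big)/(1-\theta),
\]
which has size $\kappa^2$.

\emph{Step 4: the choice of $h$.} Since $q(e)=(1-\theta)f+\theta^2$, we have
\[
f/\pi=q(e)/(\pi(1-\theta))-\gamma(\theta),\qquad |q(e)|\le\kappa^2 .
\]
If $|\theta|<|\theta_0|$, put $h=\theta/\sqrt\pi$. Otherwise put $h=h_0+c_1\sigma$, where $c_1=\theta_0^2/(\pi(1-\theta_0)^2)$. By the choice of $\theta_0$, we have $c_1^2=1/(\pi(1-\theta_0)^3)$, which is the second Taylor coefficient of $\gamma$ at $\theta_0$. Modulo regular functions, $\gamma(\theta)+h^2+h$ is therefore equal in the two cases to
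\[
\gamma_1=\frac{\theta}{\sqrt\pi}+\frac{\theta^3}{\pi(1-\theta)},\qquad\text{resp.}\qquad
\gamma_1=\frac{\sigma^3}{\pi(1-\theta_0)^3(1-\theta)} .
\]
After a refinement, either $\gamma_1$ is a monomial larger than $\kappa^2/|\pi|$, or $|\gamma_1|\le\kappa^2/|\pi|$. Here we use that $\max(|\sigma|,\kappa/\|v\|)$ has monomial square and that $(\kappa/\|v\|)^3\le\kappa^2$.

In the first situation, scale $\alpha$ by $1+\varepsilon$, resp.\ by $1+\varepsilon\sigma/\theta$. This flow preserves $\kappa$ and $\kappa_0$, and $D\gamma_1/\gamma_1$ is a unit. So $f/\pi-h^2-h$ is clean of size $|\gamma_1|$.

In the second situation, $f/\pi-h^2-h$ has size at most $\kappa^2/|\pi|$. It is regular if $\kappa^2=|\pi|$. Otherwise the flow \eqref{good} has $|Dh|\le\kappa|\pi|^{-1/2}<\kappa^2/|\pi|$. So the function is clean of size $\kappa^2/|\pi|\ge|u|^2$.

\emph{Step 5: the last blow-up.} If $|\theta|>\kappa$ above a critical point, then $f$ is a monomial. At all other points $|f|\le\kappa^2$. By Steps 1 and 3, wherever $\max(|f|,\omega^2)$ is not yet monomial, we have $f=\nu t_1$, with $|\nu|=\kappa^2$ and $t_1$ a transversal coordinate. So Lemma \ref{diag}(a) applies. Above such a point, either $f$ is a monomial with $d\log f\ne0$, or $f$ is a monomial of size $\omega^2$ times a free coordinate. In both cases $h=0$ works.
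\end{proof}

\subsection{Change of frame}
We let $\cG$ act on the line spanned by $u$ modulo $2$ through $(E\oplus tE)/t$.

\begin{Lemma}\label{indep}
The sizes $|v|$, $\mathfrak a_\tau$, $\mathfrak b_\tau$, $\kappa$, $\kappa_0$ and $\max(|f|,\omega^2)$ depend only on $\cW$, on $|u|$, and on the line of $u$ modulo $2$. They are unchanged by elements of $\cG$ that keep $\cW$ in $U$.
\end{Lemma}

\begin{proof}
All of them are unchanged when $u$ is multiplied by a unit. The sizes $|v|$ and $\mathfrak a_\tau$ are the norms of $u$ for the lattices $\pi^{-1}\cN$ and $\pi^{-1}\cN+\tau E$. Since $2E\subset\cN\subset E$, the claim holds for them.

For the others, transport everything by $k_+^{-1}$. By \eqref{act}, this amounts to fixing $\cW$, replacing $q$ by $q+\pi S(x,x)$ with $S$ integral and symmetric, and changing $u$ by a vector of size at most $|\pi u|$. Then $N/2$ becomes $N/2+\pi S$. Both $2\pi N^{-1}$ and $2\pi N'^{-1}$ are integral, so $N'$ is obtained from $N$ by multiplying, on either side, by an invertible integral matrix. Thus the lattices $N\cW$ and $N^{-1}\cW^\vee$ do not change. It follows that the weights defining $\mathfrak b_\tau$, and the norm $\|\cdot\|$, do not change.

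Now $\lambda=-b(u,\cdot)|_\cW$ changes by at most $|\pi u|$, which settles $\mathfrak b_\tau$. Also $|(N'/2)(y'-y)|\le|\pi u|$. Hence $\|y'-y\|$ and $\|u'-u\|$ are at most $\omega$, which settles $\kappa$ and $\kappa_0$. Finally,
\[
f'-f=\pi S(y',y')+q(y'-y)-2b(u,y'-y)
\]
has size at most $\omega^2$.
\end{proof}

\section{Application to Shimura varieties}\label{shimura}

\subsection{Quadratic forms on $2$-divisible groups}
We use the following results, all valid for $p=2$.
\begin{itemize}
\item Over a complete local ring with residue field $k$, $p$-divisible groups are equivalent to Dieudonn\'e displays, compatibly with Dieudonn\'e crystals \cite[Theorems A and B]{La}.
\item Let $R=\mathfrak S/\mathcal E$ be regular, where $\mathfrak S$ is a power series ring over $\Zb_p$ whose Frobenius raises the variables to the $p$-th power. Then $p$-divisible groups over $R$ are also equivalent to Breuil windows $(\cP,\cP_1,F_1)$ over $\mathfrak S$, compatibly with duality, base change and displays \cite[\S6]{La}. The quotient $\cP/\mathcal E$ is the de Rham homology, and $\cP_1$ is the preimage of the Hodge filtration.
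\item If $R$ is a discrete valuation ring, the window comes from Kisin's module of the Tate module \cite[\S1]{KM}.
\end{itemize}

For a complete local $O'$-algebra $(R,\mathfrak m)$, de Rham homology has a crystalline trivialization over $R/(\varpi,\mathfrak m^2)$. We call an object \emph{horizontal} if it is constant in this trivialization. The role of this condition for local models is explained in \cite{RZ,KPZ}.

\begin{Lemma}\label{forms}
Let $R$ be reduced and flat over $O'$, and let $X$ be a $2$-divisible group over $R$. Let $X\to X^\vee$ be a homomorphism that induces symmetric forms $b$. Suppose that $q(x)=b(x,x)/2$ is integral on the Tate module at every integral point. Then $q$ is integral on the Dieudonn\'e module of $X_k$, and on the window if $R$ is regular. It is integral and horizontal on the de Rham homology.
\end{Lemma}

\begin{proof}
At an integral point, the window and the Tate module become isomorphic, with their forms, over the Witt vectors of an algebraically closed field containing $\mathfrak S/2$. So $q$ is integral on the window, and hence on the display and the Dieudonn\'e module. For regular $R$, apply this to the integral points that send the variables to powers of a single variable.

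For the last assertion, use displays $(\cP,\cP_1,F_1)$ over a frame with ideal $I$, Frobenius $\varphi$ and divided Frobenius $\varphi_1$. By a quadratic form on a display we mean a form with $q(\cP_1)\subset I$ and $q(F_1x)=\varphi_1q(x)$. In a normal decomposition with structure matrix $\Psi$, the second condition reads
\[
q\circ\Psi=\varphi_1(q_{11})+\varphi(q_{10})+\vartheta\varphi(q_{00}),
\]
where $\varphi=\vartheta\varphi_1$ on $I$.

Let $R_2\to R_1$ be a small extension of Artin rings. On the kernel of the map of Zink rings, $\varphi$ vanishes, and $\varphi_1$, extended by the trivial divided powers, is pointwise nilpotent. So a solution over $R_1$ lifts uniquely to the display relative to $R_2\to R_1$. It lifts to a given display over $R_2$ exactly when the Hodge filtration is isotropic for it. Thus the locus in ${\rm Spf}\,R$ to which $q$ lifts from $X_k$ is closed. It contains all integral points, so it is everything. The uniqueness of the relative lift gives horizontality.
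\end{proof}

We will also use the following remark. Let $P$ be a generically nonzero $2$-torsion section of an abelian scheme over a flat base, and let $I_P$ be the ideal of its intersection with the zero section. If $I_P$ is invertible, the closure of $\langle P\rangle$ is a finite flat subgroup, since its algebra is $\cO\oplus I_P$.

\subsection{Cases (A), (B) and (C)}
Let $K'=\cG(\Z_p)$, so that $K'=K$ in cases (A) and (B). Let $\cS$ be the closure of $\Sh_{K'}$ in the moduli scheme of polarized abelian schemes $A_T$ with $B$-action attached to $T$.

\begin{Proposition}\label{diagram}
The frames of $H_1^{\rm dR}(A_T)$ form a $\cG$-torsor over $\cS$. At each point of $\cS(k)$ there is a horizontal frame, and any such frame defines a closed immersion of the formal neighborhood into $\Mloc$.
\end{Proposition}

\begin{proof}
For odd $p$, see \cite{RZ,P}. Let $p=2$. By Lemma \ref{forms}, the de Rham homology is a structured module with horizontal forms.

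Lift the given point to an integral point. The Dieudonn\'e lattices $\mathbb D(\Lambda')$ have the same colengths and duality relations as the $\Lambda'\in\mathcal L$, and they are even when $\Lambda'$ is. In case (C) we also have $\mathbb D(M)\neq\mathbb D(M')$. Indeed, the windows of $M$ and $M'$ give two isotropic lines in a non-degenerate quadratic plane over the discrete valuation ring $\mathfrak S/2$, and these lines are generically distinct.

By \S\ref{lattices}, the Dieudonn\'e module of $A_T$ therefore has a frame. Extend it horizontally to first order, and lift it by Lemma \ref{rigid}. By Serre--Tate and Grothendieck--Messing theory, the resulting map to $\Mloc$ is injective on tangent spaces.
\end{proof}

Let $Y$ be the modification of Theorem \ref{Y} or Proposition \ref{YC}. Twist it by the torsor, as in \cite[\S2]{P}, and let $\cY\to\cS$ be the closure of the generic fiber in the resulting projective $\cS$-scheme. The formal neighborhoods of $\cY$ are closed in those of $Y$ and have the same dimension. The latter are integral, so the two agree.

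In cases (A) and (B), $\cY$ is thus semi-stable and defined over $O_F$. It maps to $\An$. This map is proper by the valuative criterion, because good reduction is an isogeny invariant. The same argument gives properness in the other cases. This proves Theorem \ref{main}(b).

In case (C), $\cY$ is toroidal. The group $K'$ acts on $L^\#/L$ through $SO_2(\mathbb F_2)$, so $\Sh_{K\cap K'}\to\Sh_{K'}$ is cyclic of degree $1$ or $3$. The normalization of $\cY$ in this cover is Kummer \'etale, hence toroidal.

The abelian schemes of $M$ and $M'$ split $C\otimes\mathbb F_4$, where $C=\ker(A_L\to A_{L^\#})$. So $C$ is a product of two Oort--Tate groups, or a Raynaud scheme over $\mathbb F_4$ \cite{TO,Ra}. Its local equations are $X_i^2=a_iX_i$, or $X_1^2=a_1X_2$ and $X_2^2=a_2X_1$, with $a_i\mid2$. Hence the coordinates of the point $P$ that generates $\Lambda/L$ are monomials. After a refinement, the scheme is semi-stable and $I_P$ is invertible. Then $A_L/\langle P\rangle$ defines a map to $\An$.

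It remains to see that $\Sh_{K\cap K'}\to\Sh_K$ has a section over a finite extension. An isometry of $M$ has determinant $1$ modulo $2$, since $\phi$ is alternating modulo $2$. The isometry $e_1\mapsto\pi^{-1}e_2$, $e_2\mapsto\bar\pi e_1$ exchanges $M$ and $M'$, and has determinant $-\bar\pi/\pi\not\equiv1$. So $K\cap SU\subset K'$. The arithmetic groups that uniformize the components of $\Sh_K$ lie in $SU$, so the cover is geometrically trivial. This proves Theorem \ref{main} in case (C).

\subsection{Case (D): the torsion point}
Apply case (A) to $M$. We get a semi-stable scheme $\cY$ with an abelian scheme $A$. Let $\Sh_1$ be the finite \'etale cover of its generic fiber that classifies the points $P\in\pi^{-1}M/M$ of odd norm. Such a point defines a lattice $L^\#\supset M$ with dual $L$. Let $\Sh_2\to\Sh_1$ be the double cover that classifies the lattices other than $M$ strictly between $L$ and $L^\#$. Then $\Sh_K$ is open and closed in $\Sh_2$.

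Let $X_0$ be the Lubin--Tate group of $F$, with a hermitian form whose value on a generator is twice a unit. Let $P_0$ be its nonzero $\pi$-torsion point. We arrange that its de Rham homology over $O'$ has a basis $e_0$ with $q(e_0)=-1$ and Hodge filtration spanned by $(t-\pi)e_0$.

Let $\cY_1$ be the closure of $\Sh_1$ in the projective $\cY$-scheme of subgroups $H\subset(A\times X_0)[\pi]$ of order $2$, embedded by $H=\langle(P,P_0)\rangle$. The Tate module of $A'=(A[2^\infty]\times X_0)/H$ is even. Locally, $H$ has an Oort--Tate equation $X^2=aX$. The map $H\to X_0[\pi]$ is multiplication by an element $\eta$, with $(a\eta)=(\pi)$.

Fix a complete local ring $R_1$ of $\cY_1$ over $O'$, and a horizontal frame for $A$ in which $\cW$ lies in $U$. The de Rham homology of $A'$ is generated over that of $A\times X_0$ by an element $\mathbf f$. We may assume that $t\mathbf f=l+\xi e_0$, with $l\in E\otimes R_1$ and $\xi\in R_1$.

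\begin{Lemma}\label{lift}
We can choose $\mathbf f$ and $\eta$ so that $\xi=\eta^2$ and $q(l)=\eta^4$, the vector $l$ is primitive and horizontal, and $\mathbf f$ is horizontal modulo $te_0$. Then $u=l/\eta^2$ and $v=gu$ satisfy \eqref{domain}.
\end{Lemma}

\begin{proof}
We first compute the map of Dieudonn\'e crystals of $H\to X_0[\pi]$ modulo $2$. Such a homomorphism is pulled back from the universal one over $\mathbb F_2[a,\eta,a']/(a\eta a')$. This ring is graded by rescaling the two Oort--Tate coordinates, and its degree zero part is $\mathbb F_2$. The crystal of an Oort--Tate group is an equivariant line bundle, so it has a homogeneous generator. The weight of this generator is $2$, as one sees on $\alpha_2$ \cite[\S4.3]{BBM}. So the map of crystals is $\eta^2$. If both Oort--Tate parameters vanish at the closed point, the generator is horizontal, because the cotangent space at the origin has no invariant vector.

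If $H$ is not \'etale, choose $\mathbf f$ horizontal and lifting this generator. After multiplying $\eta$ by a constant, we have $\xi\equiv\eta^2\pmod2$. If $H$ is \'etale, both sides vanish modulo $2$, and we choose any horizontal $\mathbf f$.

By Lemma \ref{forms}, $q(\mathbf f)=(q(l)-\xi^2)/\pi\bar\pi$ is integral and horizontal. In particular, $l$ is primitive. Change $l$ by twice a horizontal vector so that $q(l)=\xi^2$. Then replace $\xi$ by $\eta^2$, and correct $l$ modulo $4$ to keep this equation. To first order, the last step changes $\mathbf f$ only by a multiple of $te_0$.

At an integral point, $c\mathbf f$ lies in the sum of the Hodge filtration $\cF'$ of $A'$ and the homology of $A\times X_0$ exactly when $c(l+\xi e_0)\in\pi gE\oplus\pi O'e_0$. The cokernel on Lie algebras is $O'/a$. Hence $\max(|gl|,|\xi|)=|\pi/a|=|\eta|$. Since $q(gl)=\eta^4$, this gives $|gl|=|\eta|$, which is \eqref{domain}.
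\end{proof}

By Lemma \ref{indep}, the sizes of \S\ref{marked} are well defined on the integral points of $\cY_1$. Let $\cX$ be the normalized blow-up of $\cY_1$ in the ideals of Proposition \ref{H}. Over $R_1$ it maps to $\cH$.

\begin{Proposition}\label{slice}
At each closed point of the special fiber of $\cX$, there is a smooth formal germ $\Sigma\subset SO(E)$ of relative dimension $n-1$ such that $\Sigma\times\widehat\cX\to\widehat\cH$ is an isomorphism. In particular, $\cX$ is toroidal.
\end{Proposition}

\begin{proof}
Let $\cX^0\subset{\rm Spec}\,R_1\times\cH$ be the closure of the graph. Its normalization is $\cX$ over $R_1$, so it suffices to prove the statement for $\cX^0$.

Let $u_i$ and $v_j$ be coordinates of maximal size. On $\cX^0$, the bundle $\cF'$ is generated by the Hodge filtration of $A\times X_0$ and
\begin{equation}\label{Fprime}
\frac{v+e_0}{v_j}-\frac{\pi u_i}{l_iv_j}\,\mathbf f,
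\end{equation}
as one checks at integral points. The coefficient of $\mathbf f$ generates $(a)$. So $\eta v_j$ is a unit on $\cX^0$.

A tangent vector to the special fiber of $\cX^0$ is determined by its image in $\cH$. Indeed, that image determines $\cF$. By \eqref{Fprime} and Lemma \ref{lift} it also determines $\cF'$ in the crystalline trivialization, since $te_0\in\cF'$ modulo $\pi$. Hence it determines $A$, $A'$ and $H$.

Now consider the map $u/v_j^2:\cH\to\mathbb A^n$. On $\cX^0$ it equals $l/(\eta v_j)^2$, so its differential vanishes at our point. Along the $SO(E)$-orbit its differential has rank $n-1$, since $\mathfrak{so}(E)\bar l=\bar l^\perp$. Choose $\Sigma$ of dimension $n-1$ on which it is injective. Then $\Sigma\times\widehat\cX^0\to\widehat\cH$ is injective on tangent spaces, so it is a closed immersion. Both sides have dimension $rs+n$, and $\widehat\cH$ is integral. So it is an isomorphism.
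\end{proof}

The sizes in Proposition \ref{clean} are $SO(E)$-invariant. We can therefore carry out its modifications globally on $\cX$. After a refinement we obtain a semi-stable scheme $\cX_1$.

The conclusion of Proposition \ref{clean} holds on $\cX_1$ itself. Indeed, $f$ is $SO(E)$-invariant. So if $|\nu|$ is the size in that conclusion, $h$ differs from its restriction to $\{1\}\times\cX_1$ by a function of size at most $|\nu|^{1/2}$, and this does not affect cleanness.

Since $l$ is primitive, $H$ embeds in $A$. So $A_{L^\#}=A/H$ and its dual $A_L$ extend to $\cX_1$.

\subsection{Case (D): the double cover}
Let
\[
R=O'[[z_1,\dots,z_m,t_1,\dots]]/(z_1\cdots z_m-\varpi)=\mathfrak S/\mathcal E
\]
be a complete local ring of $\cX_1$, where $\mathfrak S=\Zb_2[[z_i,t_j]]$. Put $R^\flat=\mathfrak S/2$, so that $R^\flat/\mathcal E=R/2$. A function of size at most $|\nu|$ over $R$ thus has a counterpart over $R^\flat$, well defined up to size $|2\nu|$. We denote it by the same letter. Sizes and cleanness over $R^\flat$ are defined by the same monomials and derivations.

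The lattices classified by $\Sh_2$ correspond to $F_1$-stable lattices in the window. These form a double cover of $R^\flat[1/\varpi]$, which we call the \emph{tilted cover}.

\begin{Proposition}\label{tilt}
The tilted cover has an equation $z^2+z=c^\flat$ with $c^\flat$ regular or clean. Moreover, if $P'$ is the generator of $\Lambda/L$ in $A_L$, then at every integral point
\[
|I_{P'}|^2=|\pi v|^2\max(1,|f|/\omega^2).
\]
\end{Proposition}

\begin{proof}
Lift the frame to the window of $A$, using Lemmas \ref{forms} and \ref{rigid}, and reduce modulo $2$. Then $\cP=E\otimes R^\flat[t]/t^2$. Lifting the generators $(t-\pi g)e_i$ of $\cF$ to a basis of $\cP_1$, we can write $\cP_1=(t+\Gamma)\cP$, with $\Gamma\equiv\pi g\pmod{\mathcal E}$. Write
\[
F_1((t+\Gamma)x)=(1+tS)\Psi x^{(2)},
\]
where $x^{(2)}$ is the $t$-linear Frobenius. Since the frame is horizontal, $S$ is constant modulo $(\varpi,\mathfrak m^2)$.

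We note a fact about windows of rank one modulo $2$. If their filtrations are generated by $a$ and $a'$, then a nonzero morphism between them has size $|a'/a|^2$. This follows from compatibility with $F_1$.

The window of $A'$ gives lifts $l^\flat$ and $\xi^\flat$ of $l$ and $\xi$, with $|\xi^\flat|=|\eta|^2$. By Lemma \ref{forms}, $q(l^\flat)$ is $\xi^{\flat2}$ times a constant congruent to $1$ modulo $\mathcal E$. There is also a primitive vector $l'$ with $\Gamma l'=a^\flat l^\flat$, where $|a^\flat|=|a|=|\pi v|$.

The lattices in question are generated over the window of $L$ by $t^{-1}(u_0+tu_1)$, with $u_0$ proportional to $l^\flat$. They are classified by $\zeta=b(u_0,u_1)/q(u_0)$. Write $u_0+tu_1=(t+\Gamma)(l'+tv_1)$, and put $z=b(\Gamma l',\Gamma v_1)/q(\Gamma l')$. Then
\[
\zeta=z+c_0,\qquad c_0=b(\Gamma l',l')/q(\Gamma l').
\]
Since $F_1$ respects $q$ and $b$ up to the same factor, the image under $F_1$ has invariant $z^2+b(l^\flat,Sl^\flat)/q(l^\flat)$. So the tilted cover is
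\begin{equation}\label{AS}
z^2+z=c_0+b(l^\flat,Sl^\flat)/q(l^\flat).
\end{equation}
The last term has size at most $|u|^2$. Its log derivatives are strictly smaller, because $l^\flat$ and $S$ are constant to first order and $q(l^\flat)$ is a constant times a square.

To compute $c_0$, lift $l'$ and $a^\flat$ to $R$. Then $\pi gl'=a^\flat(l+\epsilon)$, with $|\epsilon|\le|\pi\eta|$. Hence
\[
\frac{b(\pi gl',l')}{(a^\flat)^2}=\frac{b(l,gl)+2b(\epsilon,gl)+b(\epsilon,g\epsilon)}{\pi}.
\]
The last two terms on the right contribute at most $|\eta|^2$. So does the ambiguity modulo $2$ on the left. Dividing by $q(l^\flat)$, we obtain
\[
c_0=w^2f/\pi+(\text{a function of size at most }|u|),\qquad w=\eta^2/\xi^\flat .
\]
Here $w$ is a unit with $|w-1|\le|2u|$, and $|f|\le|u||v|$.

If $|v|<|\pi|^{-1}$, then $(w^2-1)f/\pi$ is bounded by a monomial smaller than $|u|^2$. So adding the $h^2+h$ of Proposition \ref{clean} to \eqref{AS} makes the right side regular or clean. If $|v|=|\pi|^{-1}$, then $|f/\pi|\le|u|^2$ and $|h^2+h|<|u|^2$. So $f/\pi$ is itself clean of size $|u|^2$, and it stays so after multiplication by $w^2$. This proves the first assertion.

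For the second, make the same computation over an integral point. It gives $\max(|\zeta|,|u|^2)=\max(|f/\pi|,|u|^2)$. The closure of $\langle P'\rangle$ corresponds to the saturated line with invariant $\zeta$. Its map to the window of $H$ has size $\min(1,|u|^2/|\zeta|)$. By the fact noted above, this size is also $|a|^2/|I_{P'}|^2$.
\end{proof}

\begin{Lemma}\label{transfer}
Over $R$, the cover $\Sh_2\to\Sh_1$ has an equation $z^2+z=c$, where $1+4c$ is a unit and $c$ is regular or clean.
\end{Lemma}

\begin{proof}
The fiber of $A_L\to A$ over $P$ is a torsor under a group scheme of order $2$. That group maps to $\mu_2$ by a generic isomorphism. So the cover is obtained by taking the square root of a unit, which we may write as $1+4c$ with $4c\in\mathfrak m$.

Consider the integral points that send each $z_i$ and $t_j$ to a positive power of a uniformizer $\pi_1$ of a field $F_1$, where $\pi_1$ is a root of $\varpi$. These points are compatible with the Frobenius of $\mathfrak S$. So at such a point, the two covers correspond under the field of norms of $F_1(\pi_1^{1/2^\infty})$. The first ramification break of this tower is the valuation of $4$, and the break of $F_1(\sqrt{1+4c})$ is smaller. By \cite{Wi}, the two covers therefore have the same Swan conductor at each such point. We recall that a right side of negative odd valuation $-j$ gives Swan conductor $j$.

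Let $|\nu|$ be the size of $c^\flat$, with $\nu=1$ if $c^\flat$ is regular. Suppose that the pole order of $c$ along $z_1=0$ exceeds that of $\nu$. Expand the leading part of $c$ along $z_1=0$ in the variables $z_i,t_j$, and let $h^2$ account for the terms whose exponents are all even. Dividing $1+4c$ by the unit $(1+2h)^2$ removes these terms and increases no pole order.

Suppose that some leading term remains. Choose the powers of $\pi_1$ so that a single such term has the least valuation, so that this valuation is odd, and so that $z_1$ is extremely small. Then the Swan conductor exceeds the valuation of $1/\nu$, which is a contradiction. So the pole order has dropped. By induction, we may assume that $c/\nu$ is regular.

If $\nu=1$, we are done. Otherwise, take $\nu$ to be a product of powers of the $z_i$. Cleanness then means that one of the following holds:
\begin{itemize}
\item[(i)] some $t_j$ occurs linearly in $c/\nu$;
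\item[(ii)] $c/\nu$ is a unit, and the exponents of $\nu$ do not all have the same parity.
\end{itemize}
Let $j_0$ be the valuation of $1/\nu$ at a test point. To test (i), send $t_j$ to $\pi_1$ and the other variables to large even powers. Then (i) holds for $t_j$ exactly when the Swan conductor is $j_0-1$. To test (ii), choose the point so that $j_0$ is odd. Then $c/\nu$ is a unit exactly when the Swan conductor is $j_0$. The same tests apply to $c^\flat$, so $c$ is clean.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
By Lemmas \ref{transfer} and \ref{cover}, the normalization of a blow-up of $\cX_1$ in $\Sh_2$ is toroidal. After a refinement it is semi-stable. By Propositions \ref{clean} and \ref{tilt}, the square of $I_{P'}$ has the size of a monomial. Since the scheme is regular, $I_{P'}$ is invertible. So $A_L/\langle P'\rangle$ is an abelian scheme, and its $O_{F_0}$-action and polarization extend from the generic fiber by normality. The union of the connected components with generic fiber $\Sh_K$ therefore maps properly to $\An\otimes O'$. It is the required model in case (D).
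\end{proof}

\begin{thebibliography}{KKMS}

\bibitem[BBM]{BBM} P. Berthelot, L. Breen, W. Messing, \emph{Th\'eorie de Dieudonn\'e cristalline II}, Lecture Notes in Math. 930, Springer, 1982.

\bibitem[BH]{BH} S. Bijakowski, V. Hernandez, \emph{On the geometry of the Pappas--Rapoport models in the (AR) case}, arXiv:2302.08295.

\bibitem[Fa]{Fa} G. Faltings, \emph{Explicit resolution of local singularities of moduli-spaces}, J. Reine Angew. Math. 483 (1997).

\bibitem[Ha]{Ha} S. Hattori, \emph{Ramification correspondence of finite flat group schemes over equal and mixed characteristic local fields}, J. Number Theory 132 (2012).

\bibitem[HLS]{HLS} Q. He, Y. Luo, Y. Shi, \emph{Regular models of ramified unitary Shimura varieties at maximal parahoric level}, arXiv:2410.04500.

\bibitem[IT]{IT} N. Imai, T. Tsushima, \emph{Affinoids in the Lubin--Tate perfectoid space and simple supercuspidal representations II: wild case}, Math. Ann. 380 (2021).

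\bibitem[J]{J} R. Jacobowitz, \emph{Hermitian forms over local fields}, Amer. J. Math. 84 (1962).

\bibitem[Ka]{Ka} K. Kato, \emph{Class field theory, $\mathcal D$-modules, and ramification on higher dimensional schemes I}, Amer. J. Math. 116 (1994).

\bibitem[KKMS]{KKMS} G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[KM]{KM} W. Kim, K. Madapusi Pera, \emph{$2$-adic integral canonical models}, Forum Math. Sigma 4 (2016); numbering as in arXiv:1512.02540.

\bibitem[KPZ]{KPZ} M. Kisin, G. Pappas, R. Zhou, \emph{Integral models of Shimura varieties with parahoric level structure, II}, arXiv:2409.03689.

\bibitem[Kr]{Kr} N. Kr\"amer, \emph{Local models for ramified unitary groups}, Abh. Math. Sem. Univ. Hamburg 73 (2003).

\bibitem[La]{La} E. Lau, \emph{Relations between Dieudonn\'e displays and crystalline Dieudonn\'e theory}, Algebra Number Theory 8 (2014).

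\bibitem[P]{P} G. Pappas, \emph{On the arithmetic moduli schemes of PEL Shimura varieties}, J. Algebraic Geom. 9 (2000).

\bibitem[RZ]{RZ} M. Rapoport, Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, Princeton, 1996.

\bibitem[Ra]{Ra} M. Raynaud, \emph{Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France 102 (1974).

\bibitem[Sa]{Sa} T. Saito, \emph{Log smooth extension of a family of curves and semi-stable reduction}, J. Algebraic Geom. 13 (2004).

\bibitem[TO]{TO} J. Tate, F. Oort, \emph{Group schemes of prime order}, Ann. Sci. \'Ecole Norm. Sup. 3 (1970).

\bibitem[Th]{Th} M. Thaddeus, \emph{Complete collineations revisited}, Math. Ann. 315 (1999).

\bibitem[Wi]{Wi} J.-P. Wintenberger, \emph{Le corps des normes de certaines extensions infinies de corps locaux; applications}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).

\bibitem[Y1]{Y1} J. Yang, \emph{Wildly ramified unitary local models for special parahorics. The odd dimensional case}, arXiv:2406.16774.

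\bibitem[Y2]{Y2} J. Yang, \emph{$2$-adic integral models of some Shimura varieties with parahoric level structure}, arXiv:2301.12981.

\bibitem[YZZ]{YZZ} J. Yang, I. Zachos, Z. Zhao, \emph{On semi-stable integral models for Shimura varieties}, arXiv:2608.07105.

\bibitem[Z]{Z} I. Zachos, \emph{Semi-stable models for some unitary Shimura varieties over ramified primes}, arXiv:2210.14043.

\bibitem[ZZ]{ZZ} I. Zachos, Z. Zhao, \emph{Semi-stable and splitting models for unitary Shimura varieties over ramified places. I, II}, arXiv:2309.16463 and arXiv:2405.06163.

\end{thebibliography}

\end{document}
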